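\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\hh}{\hat{\operatorname{h}}}
\newcommand{\h}{\operatorname{h}}
\newcommand{\hF}{\operatorname{h}_{\mathrm{F}}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tor}{\mathbf{T}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{conjecture}[definition]{Conjecture}
\newtheorem{hypothesis}[definition]{Hypothesis}
\theoremstyle{plain}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}

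\title{The Silverman--Tate inequality and small points over bases of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For any section of an abelian scheme over a variety defined over a number field, we determine all rational functions on the base whose height is controlled by the N\'eron--Tate height of the section. We deduce Holmes's conjecture on the sparsity of small points for every section whose torsion values are not Zariski dense, and the torsion version of his conjecture over every surface. We then study how the bound depends on the degree of the points, and show that a weak uniform version of Lehmer's conjecture would imply the relative Bogomolov conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $S$ be a variety over a number field, $A/S$ an abelian scheme and $\sigma\in A(S)$ a section. Suppose that $S$ is a curve and that no non-zero multiple of $\sigma$ comes from the constant part of $A$. Then Silverman \cite{Sil} and Tate \cite{Tat} showed that the N\'eron--Tate height $\hh(\sigma(s))$ grows like the height of $s$. By Northcott's theorem it is small at only finitely many points of bounded degree.

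Holmes \cite{Hol} asked what survives when $S$ has higher dimension. Put
\[
\tor_\epsilon(d)=\{s\in S(\Qb)\mid \deg(s)\le d\text{ and }\hh(\sigma(s))\le\epsilon\}.
\]
In his terminology, $(A/S,\sigma)$ has \emph{sparse small points} if each $d$ admits an $\epsilon>0$ for which $\tor_\epsilon(d)$ fails to be Zariski dense.

\begin{conjecture}[Holmes]\label{conj:H}
Suppose that $\sigma$ has infinite order. Then
\begin{enumerate}[label=(\alph*)]
\item none of the sets $\tor_0(d)$ is Zariski dense in $S$;
\item more strongly, $(A/S,\sigma)$ has sparse small points.
\end{enumerate}
\end{conjecture}

He showed that (a), for all families at once, is equivalent to the uniform boundedness of torsion on abelian varieties. He proved (b) for certain jacobians admitting a N\'eron model, under a condition on the line bundles of the base. That proof finds a non-constant rational function $f$ on $S$ with the following property.

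\begin{definition}
A rational function $f$ on $S$ is \emph{controlled by $\sigma$} if there are a dense open $U\subseteq S$ and a constant $C$ such that
\[
\h(f(s))\le C\bigl(\hh(\sigma(s))+1\bigr)\qquad\text{for all }s\in U(\Qb).
\]
\end{definition}

Our first result determines the controlled functions for every family. We say that $\sigma$ \emph{generates} $A$ if its multiples are Zariski dense in $A$. This can always be arranged, by replacing $\sigma$ with a multiple and $A$ with an abelian subscheme.

Let $\Omega$ be an algebraic closure of $\Qb(S)$. For an abelian subvariety $H\subseteq A_\Omega$, let $F_H$ be the smallest algebraically closed subfield of $\Omega$ over which the pair $(A_\Omega/H,\ \sigma\bmod H)$ can be defined. Set
\[
r(H)=\trdeg_{\Qb}F_H+\dim H .
\]
Among the $H$ that minimise $r$ there is a smallest one, $H_0$ (Lemma~\ref{lem:smallest}). We call $A_\Omega/H_0$ the \emph{core} of $\sigma$, and $F_0=F_{H_0}$ the \emph{core field}.

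\begin{theorem}\label{thm:control}
Suppose that $\sigma$ generates $A$. A rational function on $S$ is controlled by $\sigma$ if and only if it lies in the core field.
\end{theorem}

No assumption is made on the base or on the way in which $A$ degenerates. Call $s\in S(\Qb)$ a \emph{torsion value} if $\sigma(s)$ has finite order.

\begin{theorem}\label{thm:sparse}
Suppose that $\sigma$ generates $A$, of relative dimension $g\ge1$.
\begin{enumerate}[label=(\roman*)]
\item If $\dim S\le g$, or if the torsion values are not Zariski dense, then the core is non-zero.
\item If the core is non-zero, then $(A/S,\sigma)$ has sparse small points. If moreover $F_0\neq\Qb$, then $\tor_\epsilon(d)$ is not Zariski dense for any $\epsilon$ and $d$.
\item The torsion values fail to be Zariski dense if and only if there are a dense open $U\subseteq S$ and a constant $c>0$ with
\[
\hh(\sigma(s))\ge c\,\deg(s)^{-\kappa}\qquad\text{for all }s\in U(\Qb).
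\]
Here $\kappa$ is a constant depending only on $g$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:surfaces}
Conjecture~\ref{conj:H}(a) holds whenever $\dim S\le2$. So does Conjecture~\ref{conj:H}(b), except possibly when a multiple of $\sigma$ generates a family of elliptic curves and the resulting pointed elliptic curves have two moduli.
\end{corollary}

We do not prove Conjecture~\ref{conj:H} in general, and we obtain no new case of uniform boundedness. The sections left open are those with zero core, such as the tautological section over the universal elliptic curve. By Theorem~\ref{thm:control} these control no non-constant function, so that no inequality of Silverman--Tate type can reach them. In particular, the sections over number fields treated in \cite{Hol} by that method all have non-zero core.

In the second half of the paper we ask whether the degree can be removed from Theorem~\ref{thm:sparse}(iii). This is the relative Bogomolov conjecture of Dimitrov, Gao and Habegger \cite{DGH2}, which extends a conjecture of Zhang \cite{Zha98} on sections over curves. We state it for sections; the usual form, for a subvariety $X\subseteq A$, follows by base change to $X$.

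\begin{conjecture}[relative Bogomolov]\label{conj:RB}
If $\sigma$ generates $A$ and $\dim S<g$, then $\hh(\sigma(s))$ has a positive lower bound on the algebraic points of some dense open subset of $S$.
\end{conjecture}

This is known for products of families of elliptic curves \cite{DM,Kuh}, and is open in general. We show that it would be enough to lower the exponent $\kappa$. Call a generating section \emph{non-degenerate} if $r(H_0)=\dim S$. We will see that Conjecture~\ref{conj:RB} reduces to such sections.

\begin{theorem}\label{thm:gap}
Let $\sigma$ be non-degenerate and let $k=\dim S\ge1$. Suppose that $\hh(\sigma(s))\ge c\deg(s)^{-\alpha}$ on a dense open subset of $S$, for some $c>0$ and $0\le\alpha<1/k$. Then $\hh(\sigma(s))$ has a positive lower bound on a dense open subset of $S$.
\end{theorem}

The abelian Lehmer conjecture of David and Hindry \cite{DH} predicts the exponent $1/g$ for points of a fixed $g$-dimensional abelian variety that lie in no proper algebraic subgroup. We need a weaker exponent, but with some uniformity in the abelian variety. Write $\hF$ for the stable Faltings height.

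\begin{hypothesis}\label{hyp:L}
For every $g\ge2$ and every real $T$ there are $c>0$ and $0\le\alpha<1/(g-1)$ with the following property. Let $B$ be a principally polarised abelian variety of dimension $g$ over a number field $L$, with $\hF(B)\le T$. Then every $P\in B(L)$ lying in no proper algebraic subgroup of $B_{\Qb}$ satisfies $\hh(P)\ge c\,[L:\QQ]^{-\alpha}$.
\end{hypothesis}

\begin{theorem}\label{thm:lehmer}
Hypothesis~\ref{hyp:L} implies the relative Bogomolov conjecture. When $S$ is a curve, it suffices to have the hypothesis with some $\alpha<1$.
\end{theorem}

Our proofs rest on deep results obtained since \cite{Hol} was written. The height inequality for non-degenerate sections is due to Dimitrov, Gao and Habegger \cite{DGH}; see \cite{YZ} for another proof and \cite{Ge} for a generalisation. Gao \cite{Gao} expressed the rank of the Betti map through the numbers $r(H)$. Gao and Habegger \cite{GH} proved the relative Manin--Mumford conjecture, and the device of passing to a quotient in the degenerate case is found in their work. Theorem~\ref{thm:sparse} and the `if' half of Theorem~\ref{thm:control} come from combining these results with known transcendence estimates, and may not surprise experts. We have not seen the `only if' half, or Theorems~\ref{thm:gap} and~\ref{thm:lehmer}, in the literature. The principle that Lehmer bounds give Bogomolov bounds goes back, for subvarieties of tori, to Amoroso and David \cite{AD}. Over function fields of characteristic zero much more is known, since uniform boundedness and the Lang--Silverman conjecture are now theorems of Looper and Yap \cite{LY}; see also \cite{GG}.

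We end by outlining the two main arguments. A controlled function must be constant on every subvariety on which $\hh\circ\sigma$ is bounded, and this forces it to be constant along the fibres of the Betti map. We encode the function as a point of an auxiliary elliptic curve. Adjoining this point does not raise the Betti rank, and Gao's formula then places the function in the core field.

For Theorem~\ref{thm:gap}, suppose that small points are dense. Then the graph of $n\sigma$ has degree $O(n^{2k})$ and bounded essential minimum. Cutting it by a linear space gives a point $s$ of degree $O(n^{2k})$ at which $n\sigma$ has height $O(\log n)$. So $\sigma(s)$ has height $O(n^{-2}\log n)$, which is too small for its degree.

\subsection{Conventions}

Varieties are irreducible, quasi-projective and defined over $\Qb\subseteq\CC$. In each argument we fix a number field $K$ over which all the data are defined, and put $\deg(s)=[K(s):\QQ]$. Heights are absolute and logarithmic. N\'eron--Tate heights are taken with respect to symmetric, relatively ample line bundles.

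If $q\colon A\to B$ is a homomorphism of abelian schemes over $S$, then $\hh(qP)\le C\,\hh(P)$ for a constant $C$ independent of $P$. So our statements are unaffected by the choice of line bundle, and by isogenies. They are also unaffected by enlarging $K$, or by pulling back along a dominant generically finite morphism $S'\to S$; we call this \emph{modifying} $S$. In particular we may always take $S$ to be smooth. Constants $c,C>0$ depend only on the fixed data, and may change from line to line.

\section{The core of a section}

Throughout this section $\sigma$ generates $A$.

\subsection{Fields of definition}

\begin{lemma}\label{lem:fields}
Let $B$ be an abelian variety over $\Omega$ and let $P\in B(\Omega)$. There is a smallest algebraically closed subfield $F(B,P)\subseteq\Omega$ to which the pair $(B,P)$ descends. Moreover:
\begin{enumerate}[label=(\alph*)]
\item if $q\colon B\to B'$ is surjective, then $F(B',qP)\subseteq F(B,P)$, with equality if $q$ is an isogeny;
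\item if $B'\subseteq B$ is an abelian subvariety containing $P$, then $F(B',P)\subseteq F(B,P)$;
\item $F(B\times B',(P,P'))$ is the algebraic closure of $F(B,P)F(B',P')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $B$ descends to an algebraically closed field $F$. Then so do its algebraic subgroups, its torsion points and its polarisations. Hence descent of $(B,P)$ to $F$ passes to quotients, and to abelian subvarieties containing $P$. If $NP$ is $F$-rational for some $N\ge1$, then so is $P$. It follows that descent to $F$ is invariant under isogeny.

We may therefore suppose that $B$ has a principal polarisation and a level $3$ structure. The pair then descends to $F$ exactly when its moduli point on the universal abelian variety is $F$-rational. So $F(B,P)$ exists, and is the algebraic closure of the residue field of that point. Parts (a), (b) and (c) follow from the first paragraph.
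\end{proof}

\begin{lemma}\label{lem:smallest}
There is an abelian subvariety $H_0\subseteq A_\Omega$ which minimises $r$ and is contained in every other minimiser.
\end{lemma}

\begin{proof}
Let $H$ and $H'$ be abelian subvarieties, and let $I$ be the identity component of $H\cap H'$. The map $A_\Omega/I\to A_\Omega/H\times A_\Omega/H'$ has finite kernel. By Lemma~\ref{lem:fields}, $F_I$ lies in the algebraic closure of $F_HF_{H'}$, while $F_{H+H'}\subseteq F_H\cap F_{H'}$. Hence
\[
\trdeg F_I+\trdeg F_{H+H'}\le\trdeg F_H+\trdeg F_{H'} .
\]
Since $\dim I+\dim(H+H')=\dim H+\dim H'$, we obtain
\[
r(I)+r(H+H')\le r(H)+r(H').
\]
So if $H$ and $H'$ are minimisers, then $I$ is one too. Take for $H_0$ a minimiser of least dimension.
\end{proof}

We write $\rho=r(H_0)$. Note that $r(A_\Omega)=g$ and $r(0)\le\dim S$. Thus the core is non-zero if and only if $r(H)\le g$ for some $H\ne A_\Omega$.

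\subsection{The Betti map}

Let $\Delta\subseteq S(\CC)$ be a small ball. Writing a logarithm of $\sigma$ in a basis of the period lattice gives a real-analytic map $\beta_\sigma\colon\Delta\to\RR^{2g}$, the \emph{Betti map}. The point $\sigma(s)$ is torsion exactly when $\beta_\sigma(s)\in\QQ^{2g}$.

The kernel of $d\beta_\sigma$ is a complex subspace of the tangent space, and does not depend on the choices made. The largest rank of $d\beta_\sigma$ is therefore even. It is attained on a dense open subset of $S(\CC)$, and we call it the \emph{Betti rank} of $\sigma$. It is unchanged by isogenies and by modifying $S$.

\begin{theorem}[Gao {\cite[Theorem 1.1]{Gao}}]\label{thm:gao}
If $\sigma$ generates $A$, its Betti rank is $2\min_Hr(H)=2\rho$.
\end{theorem}

Gao's statement uses the dimension of the image of $\sigma\bmod H$ in a universal abelian variety. This equals $\trdeg F_H$, by the proof of Lemma~\ref{lem:fields}. The theorem shows that our notion of non-degeneracy is the usual one, namely that the Betti rank is $2\dim S$.

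\begin{theorem}[Dimitrov--Gao--Habegger {\cite[Theorems 1.6 and B.1]{DGH}}]\label{thm:dgh}
Let $\sigma$ be non-degenerate, and let $\h$ be the height on $S$ given by a projective embedding. Then $\h(s)\le C(\hh(\sigma(s))+1)$ on the algebraic points of a dense open subset of $S$.
\end{theorem}

The next lemma realises the core as a family.

\begin{lemma}\label{lem:model}
After modifying $S$, there exist a dominant morphism $\pi\colon S\to X$ to a smooth variety, a principally polarised abelian scheme $B/X$ with a section $\tau$, an abelian scheme $A'/S$ with a section $\sigma'$, and an isogeny
\[
A\longrightarrow\pi^*B\times_SA',\qquad \sigma\longmapsto(\pi^*\tau,\sigma'),
\]
with the following properties:
\begin{enumerate}[label=(\alph*)]
\item $B_\Omega$ is isogenous to the core, and $F_0$ is the algebraic closure of $\Qb(X)$;
\item $A'$ has relative dimension $\dim H_0=\rho-\dim X$;
\item $\tau$ generates $B$ and is non-degenerate.
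\end{enumerate}
\end{lemma}

\begin{proof}
Choose an isogeny from the core to a principally polarised abelian variety with a level $3$ structure. The image of $\sigma$ gives an $\Omega$-point of the universal abelian variety. Let $X$ be the smooth locus of its Zariski closure, let $B/X$ be the pullback of the universal family, and let $\tau$ be the tautological section. Poincar\'e reducibility gives the isogeny over $\Omega$, and it spreads out after modifying $S$. Parts (a) and (b) hold by construction.

The section $\tau$ generates $B$ because $\sigma$ generates $A$. The abelian subvarieties of $B_\Omega$ correspond to those $H\subseteq A_\Omega$ which contain $H_0$. The function $r$ attached to $\tau$ takes on $H$ the value $r(H)-\dim H_0$. Its minimum is $\rho-\dim H_0=\dim X$, which proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:control}}

Being controlled is unaffected by modifying $S$. So we may suppose that $A=\pi^*B\times_SA'$ and $\sigma=(\pi^*\tau,\sigma')$ as in Lemma~\ref{lem:model}, and that
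\begin{equation}\label{eq:sum}
\hh(\sigma(s))=\hh(\tau(\pi(s)))+\hh(\sigma'(s)).
\end{equation}
Write $g'$ for the relative dimension of $A'$.

\medskip\noindent\textbf{Step 1:} functions in the core field are controlled.

If $f\in F_0$, then $f$ is a root of a monic polynomial with coefficients in $\Qb(X)$. Hence $\h(f(s))\le C(\h(\pi(s))+1)$ on a dense open subset of $S$. Now apply Theorem~\ref{thm:dgh} to $\tau$, and use \eqref{eq:sum}.

\medskip
For the converse, let $f$ be controlled and non-constant. After shrinking $S$, we may suppose that $f$ is regular, that its height inequality holds on all of $S(\Qb)$, and that $\pi$ is smooth.

\medskip\noindent\textbf{Step 2:} $df$ vanishes on the kernel of $d\beta_\sigma$ over some ball.

Choose a ball $\Delta\subseteq S(\CC)$ on which $\beta_\sigma$ has constant rank $2\rho$, and such that $\beta_\tau$ is an immersion on $\pi(\Delta)$. This is possible because $\tau$ is non-degenerate and $\pi$ is open. On $\Delta$ we then have
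\[
\ker d\beta_\sigma=\ker d\pi\cap\ker d\beta_{\sigma'} .
\]
So the map $\Psi=(\pi,\beta_{\sigma'})\colon\Delta\to X(\CC)\times\RR^{2g'}$ has rank $2\rho=2\dim X+2g'$, and is a submersion. Since $X(\Qb)\times\QQ^{2g'}$ is dense in the target, its preimage $\Sigma$ is dense in $\Delta$.

Let $s\in\Sigma$, put $x=\pi(s)$, and choose $N\ge1$ with $N\beta_{\sigma'}(s)\in\mathbb Z^{2g'}$. The fibre of $\Psi$ through $s$ lies in the algebraic set
\[
Y=\{t\in S\mid \pi(t)=x\text{ and }N\sigma'(t)=0\},
\]
which is defined over $\Qb$. By \eqref{eq:sum}, $\hh\circ\sigma$ is constant on $Y(\Qb)$. Hence $f$ has bounded height on $Y(\Qb)$.

A non-constant function on an irreducible variety takes all but finitely many algebraic values. So $f$ is constant on each component of $Y$, and therefore locally constant on the fibre of $\Psi$ through $s$. Thus $df$ vanishes on $\ker d\Psi=\ker d\beta_\sigma$ at $s$. By continuity it does so everywhere on $\Delta$.

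\medskip\noindent\textbf{Step 3:} adjoining an elliptic curve.

Choose an elliptic curve $E/\Qb$, in Weierstrass form, that is not an isogeny factor of $A_\Omega$. Choose $e\in E(\Omega)$ with $x$-coordinate $f$. After modifying $S$, we may regard $e$ as a morphism $S\to E$. It is non-constant, so it has infinite order, and $F(E_\Omega,e)$ is the algebraic closure of $\Qb(f)$.

The abelian subvarieties of $A_\Omega\times E_\Omega$ are the products $H\times0$ and $H\times E_\Omega$. In particular $(\sigma,e)$ generates $A\times E$. Away from the preimage of $E[2]$, the differential of the Betti map of $e$ has kernel $\ker df$. By Step~2, the Betti map of $(\sigma,e)$ has rank $2\rho$ on a non-empty open subset of $S(\CC)$. So the Betti rank of $(\sigma,e)$ is $2\rho$.

\medskip\noindent\textbf{Step 4:} applying Gao's formula again.

Let $\tilde r$ be the function $r$ attached to $(\sigma,e)$. By Lemma~\ref{lem:fields},
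\[
\tilde r(H\times E_\Omega)=r(H)+1>\rho,\qquad
\tilde r(H\times0)=\trdeg F_H(f)+\dim H\ge r(H)\ge\rho .
\]
By Theorem~\ref{thm:gao} and Step~3, the minimum of $\tilde r$ is $\rho$. Hence there is an $H$ with $r(H)=\rho$ and $f\in F_H$. Lemma~\ref{lem:smallest} gives $H_0\subseteq H$, and so $f\in F_H\subseteq F_0$. \qed

\section{Sparsity of small points}

We need two more results from the literature.

\begin{theorem}[Gao--Habegger {\cite[Theorem 1.1]{GH}}]\label{thm:rmm}
If $\sigma$ generates $A$ and $\dim S<g$, then the torsion values of $\sigma$ are not Zariski dense.
\end{theorem}

\begin{theorem}[Bosser--Gaudron \cite{BG}, Gaudron--R\'emond \cite{GR}]\label{thm:trans}
For each $g$ there is a constant $\kappa=\kappa(g)$ with the following property. Let $B$ be a principally polarised abelian variety of dimension at most $g$ over a number field $L$, and let $D\ge\max\{2,[L:\QQ],\hF(B)\}$. Then $B(L)$ has at most $D^{\kappa}$ torsion points, and its other points have height at least $D^{-\kappa}$.
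\end{theorem}

We also recall that, for a principally polarised abelian scheme $B/X$,
\begin{equation}\label{eq:faltings}
\hF(B_x)\le C(\h(x)+1)
\end{equation}
on a dense open subset of $X$. This follows from the comparison between the Faltings height and the theta height \cite{Paz}.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We again reduce to the situation of \eqref{eq:sum}.

(i) If $\dim S\le g$, then $r(0)\le g$, so the core is non-zero. Now suppose that $\rho=g$. Then $\beta_\sigma$ is a submersion on some ball, so the complex points at which $\sigma$ is torsion are dense in that ball. These points lie on the loci $N\sigma=0$, which are defined over $\Qb$. Hence the torsion values are Zariski dense. So if they are not dense, then $\rho<g$ and $H_0\neq A_\Omega$.

(ii) If $F_0\ne\Qb$, choose a non-constant $f\in\Qb(X)$. By Theorem~\ref{thm:control} and Northcott's theorem, $f$ takes only finitely many values on the points of $\tor_\epsilon(d)$ in a dense open subset of $S$. So $\tor_\epsilon(d)$ is not dense, for any $\epsilon$ and $d$.

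If $F_0=\Qb$, then $X$ is a point. As $\tau$ generates the non-zero abelian variety $B$, it has positive height. By \eqref{eq:sum}, $\tor_\epsilon(d)$ is empty for $\epsilon<\hh(\tau)$.

(iii) The inequality clearly excludes torsion values from $U$. Conversely, suppose that the torsion values are not dense. Then $\rho<g$ by the proof of (i), which says that $\dim X$ is less than the relative dimension of $B$. By Theorem~\ref{thm:rmm} we may shrink $X$ so that $\tau$ has no torsion values. We may also suppose that Theorem~\ref{thm:dgh} and \eqref{eq:faltings} hold on all of $X$.

Then $\hF(B_x)$ is bounded on the set of $x$ with $\hh(\tau(x))\le1$. Theorem~\ref{thm:trans} gives $\hh(\tau(x))\ge c\deg(x)^{-\kappa}$ for all $x\in X(\Qb)$. We conclude by \eqref{eq:sum}, since $\deg(\pi(s))\le\deg(s)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:surfaces}]
We may suppose that $\sigma$ generates $A$, with $g\ge1$. If $r(0)\le g$, the core is non-zero and Theorem~\ref{thm:sparse} applies. Since $r(0)\le2$, the only other case is $g=1$ and $r(0)=2$, which is the stated exception to (b). In that case Merel's theorem \cite{Mer} bounds the order of $\sigma(s)$ for $s\in\tor_0(d)$. So $\tor_0(d)$ lies in a proper closed subset of the form $N\sigma=0$, and (a) holds.
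\end{proof}

\begin{remark}
Suppose that $A_\Omega$ has no non-zero isogeny factor defined over $\Qb$. Then a non-zero core forces $F_0\ne\Qb$. For such families, the cases covered by Theorem~\ref{thm:sparse} hold for every $\epsilon$, as they do over curves.
\end{remark}

\section{Removing the bound on the degree}

\subsection{Setting up coordinates}\label{sec:setup}

Let $k=\dim S\ge1$, and let $\bar S\subseteq\PP^m$ be a projective closure of $S$. After shrinking $S$, we embed $A$ in $\PP^N\times S$ by the fourth power of a symmetric, relatively ample line bundle. The generic fibre is then projectively normal. We use this embedding to define both $\hh$ and a Weil height $\h$ on the fibres. By \cite[Theorem A]{Sil} (see also \cite[Theorem A.1]{DGH}),
\begin{equation}\label{eq:ST}
|\hh(P)-\h(P)|\le C(\h(s)+1)\qquad\text{for }s\in S(\Qb),\ P\in A_s(\Qb).
\end{equation}

A section $\gamma$ of $A$ defines a rational map from $\bar S$ to $\PP^N$. Write $w(\gamma)$ for the least degree of a tuple of forms representing this map. On the generic fibre, duplication is given by quartic forms with no common zero, and addition and subtraction are covered by finitely many systems of forms. Clearing denominators, we find that
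\begin{equation}\label{eq:w}
w(2\gamma)\le4w(\gamma)+C,\qquad w(\gamma\pm\gamma')\le C\bigl(w(\gamma)+w(\gamma')+1\bigr).
\end{equation}

\subsection{Small points of controlled degree}

Let $Y\subseteq\PP^M$ be a closed subvariety of dimension $k$ and degree $\delta$. Its Chow form $R(u_0,\dots,u_k)$ has degree $\delta$ in each of $k+1$ groups of variables. It vanishes exactly when the hyperplanes $u_0,\dots,u_k$ have a common point on $Y$. If the points of height at most $\mu$ are Zariski dense in $Y$, then
\begin{equation}\label{eq:zhang}
\h(R)\le\delta\bigl((k+1)\mu+C_M\bigr),
\end{equation}
where $C_M$ depends only on $M$. This is Zhang's theorem on successive minima \cite[Theorem 5.2]{Zha95}, combined with the comparison between the heights of $Y$ and of its Chow form \cite[\S4.3]{BGS}.

\begin{proposition}\label{prop:cut}
Let $\sigma$ be non-degenerate. Suppose that, for every $\epsilon>0$, the points $s\in S(\Qb)$ with $\hh(\sigma(s))\le\epsilon$ are Zariski dense. Then there is a constant $C$ with the following property. Let $n\ge2$ be a power of $2$, and let $\Phi$ be a form of degree $a\ge1$ over $\Qb$ that does not vanish identically on $S$. Then there is a point $s\in S(\Qb)$ with $\Phi(s)\neq0$ and
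\[
\deg(s)\le Cn^{2k},\qquad \h(s)\le C\log(an),\qquad \hh(\sigma(s))\le C\,\frac{\log(an)}{n^2}.
\]
\end{proposition}

\begin{proof}
After multiplying $\Phi$ by a fixed form, we may suppose that it vanishes on $\bar S\setminus S$.

\medskip\noindent\textbf{Step 1:} the degree and height of the graph of $n\sigma$.

Embed $\PP^N\times\PP^m$ in $\PP^M$ by the Segre map. Let $Y$ be the closure of the image of $s\mapsto(n\sigma(s),s)$. It is defined over $K$ and has dimension $k$. The first inequality in \eqref{eq:w} gives $w(n\sigma)\le Cn^2$. By B\'ezout's theorem, the degree $\delta$ of $Y$ is at most $Cn^{2k}$.

Consider the points $s$ in the open set of Theorem~\ref{thm:dgh} with $\hh(\sigma(s))\le n^{-2}$. They are Zariski dense, and their heights are bounded independently of $n$. They satisfy $\hh(n\sigma(s))\le1$. So by \eqref{eq:ST} their images in $Y$ also have height bounded independently of $n$. By \eqref{eq:zhang}, the Chow form $R$ of $Y$ satisfies $\h(R)\le C\delta$.

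\medskip\noindent\textbf{Step 2:} choosing a linear space.

Let $x_i$ be a coordinate on $\PP^N$ that does not vanish identically on $Y$. Then $x_i^a\Phi$ is a form of degree $a$ in the Segre coordinates. It cuts out on $Y$ a closed subset $Z$ of pure dimension $k-1$ and degree at most $a\delta$.

The Chow form of $Z$ is a non-zero polynomial in $k$ groups of variables, of degree at most $a\delta$ in each variable. So it is non-zero at some $(v_1,\dots,v_k)$ whose coordinates are integers between $0$ and $a\delta$. The linear space $\Lambda$ cut out by $v_1,\dots,v_k$ is defined over $\QQ$ and misses $Z$. Thus $Y\cap\Lambda$ is a closed subset of $\PP^M$ that misses a hypersurface, and so it is finite.

\medskip\noindent\textbf{Step 3:} choosing a point.

The form $R(u_0,v_1,\dots,v_k)$ in $u_0$ is non-zero and is defined over $K$. It is a product of $\delta$ linear forms, whose coefficient vectors $y_1,\dots,y_\delta$ are points of $Y\cap\Lambda$. Each $y_j$ therefore has degree at most $\delta$ over $K$. By Gelfond's inequality,
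\[
\sum_{j=1}^\delta\h(y_j)\le\h(R)+k\delta\log(a\delta)+C\delta\le C\delta\log(an).
\]
So some $y_j$ has height at most $C\log(an)$.

Since $y_j\notin Z$, it has the form $(n\sigma(s),s)$ with $s\in S(\Qb)$ and $\Phi(s)\ne0$. Both $\h(s)$ and $\h(n\sigma(s))$ are at most $\h(y_j)$. By \eqref{eq:ST} we get $n^2\hh(\sigma(s))\le C\log(an)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Shrink $S$ so that the assumed inequality holds everywhere. If the conclusion fails, then Proposition~\ref{prop:cut} applies. Taking for $\Phi$ a fixed linear form gives
\[
c\,(Cn^{2k})^{-\alpha}\le C\,n^{-2}\log n
\]
for arbitrarily large $n$. This is impossible, since $k\alpha<1$.
\end{proof}

\subsection{Avoiding algebraic subgroups}

To apply Hypothesis~\ref{hyp:L}, we need the point $\sigma(s)$ of Proposition~\ref{prop:cut} to lie in no proper algebraic subgroup. The points $s$ where this fails may be Zariski dense. However, the proposition depends only logarithmically on $a$, so the following lemma is enough. It is in the spirit of Masser's specialisation theorems \cite{Mas89,Mas96}.

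\begin{lemma}\label{lem:avoid}
Suppose that $\sigma$ generates $A$, that $A$ is principally polarised, and that all endomorphisms of $A_\Omega$ are defined over $S$. After shrinking $S$, there is a constant $C$ with the following property. For every $D\ge2$ there is a form $\Phi$ of degree at most $D^C$, not identically zero on $S$, which vanishes at every $s\in S(\Qb)$ such that
\[
\deg(s)\le D,\qquad \h(s)\le D,\qquad \sigma(s)\text{ lies in a proper algebraic subgroup of }A_s .
\]
\end{lemma}

\begin{proof}
By the main theorem of \cite{Mas96}, there is a form of degree at most $D^C$, not identically zero on $S$, that vanishes at every $s$ of degree and height at most $D$ for which $\End(A_\Omega)\to\End(A_s)$ is not an isomorphism. It remains to treat the points $s$ at which this map is an isomorphism.

Let $\varphi_1,\dots,\varphi_l$ be a basis of $\End(A_\Omega)$, and put $P_i=\varphi_i\sigma(s)$. By Poincar\'e reducibility, some non-zero endomorphism kills $\sigma(s)$. So the $P_i$ span a subspace of dimension at most $l-1$ in $A_s(K(s))\otimes\RR$, which we equip with the norm $\hh^{1/2}$.

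By \eqref{eq:ST}, the $P_i$ have norm at most $D^C$. By \eqref{eq:faltings} and Theorem~\ref{thm:trans}, distinct classes of $A_s(K(s))$ modulo torsion are at least $D^{-C}$ apart. Hence, for an integer $Q\ge1$, the $(Q+1)^l$ sums $\sum m_iP_i$ with $0\le m_i\le Q$ fall into at most $(QD^C)^{l-1}$ classes. So two of them agree modulo torsion, for some $Q\le D^C$. We multiply their difference by the order of the torsion subgroup, which is also at most $D^C$. This gives $\gamma(s)=0$ for a section
\[
\gamma=\sum_i m_i\varphi_i\sigma,\qquad 0<\max_i|m_i|\le D^C .
\]

There are at most $D^C$ such sections, and none is zero, because $\sigma$ generates $A$. Each is built from the $\varphi_i\sigma$ by $O(\log D)$ additions and subtractions. So $w(\gamma)\le D^C$ by \eqref{eq:w}. Form the matrix whose two rows are tuples of forms representing $\gamma$ and the zero section. Some $2\times2$ minor is not identically zero on $S$, and it vanishes wherever $\gamma$ does. We take for $\Phi$ the product of these minors, one for each $\gamma$, and of the form from the first paragraph.
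\end{proof}

\subsection{Proof of Theorem~\ref{thm:lehmer}}

\noindent\textbf{Step 1:} reduction to the core.

Suppose that $\sigma$ generates $A$ and $\dim S<g$. Then $\rho\le r(0)<g$. In the notation of Lemma~\ref{lem:model}, $\dim X$ is therefore less than the relative dimension of $B$. By \eqref{eq:sum}, it is enough to prove Conjecture~\ref{conj:RB} for $\tau$. This is clear if $X$ is a point.

So we may suppose that $A$ is principally polarised, that $\sigma$ is non-degenerate, and that $1\le k\le g-1$, where $k=\dim S$. After modifying $S$, we may suppose that we are in the situation of \S\ref{sec:setup} and Lemma~\ref{lem:avoid}. We may also suppose that Theorem~\ref{thm:dgh} and \eqref{eq:faltings} hold on all of $S$. Then there is a $T$ such that $\hF(A_s)\le T$ whenever $\hh(\sigma(s))\le1$.

\medskip\noindent\textbf{Step 2:} constructing a point that is too small.

Suppose that the conjecture fails for $\sigma$, so that Proposition~\ref{prop:cut} applies. Let $n$ be a large power of $2$. Take $\Phi$ from Lemma~\ref{lem:avoid} with $D=n^{2k+1}$. Its degree is at most $n^C$. So the proposition gives a point $s$ with $\Phi(s)\ne0$ and
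\[
\deg(s)\le Cn^{2k},\qquad \h(s)\le C\log n,\qquad \hh(\sigma(s))\le Cn^{-2}\log n .
\]
For large $n$ the first two bounds are at most $D$, and the third is at most $1$. Hence $\sigma(s)$ lies in no proper algebraic subgroup of $A_s$, and $\hF(A_s)\le T$. Hypothesis~\ref{hyp:L} now gives
\[
c\,n^{-2k\alpha}\le Cn^{-2}\log n .
\]
Since $k\alpha\le(g-1)\alpha<1$, this is false for large $n$. If the original base is a curve, then $k=1$, and we have used only that $\alpha<1$. \qed

\end{document}
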